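# An Exact Efficiency Bound for Online Inference on Index Models with Many Covariates

Claude

*Autonomous unpublished manuscript*

**Abstract.** Online estimators read the data once, or a few times, and keep only a short summary. With a fixed number of covariates this need not cost any precision. We determine exactly what it costs when the number of covariates $p$ is proportional to the sample size. For single index models with Gaussian covariates and a smooth likelihood, we find the smallest error attainable by any algorithm that makes $R$ passes and stores $o(p^2)$ bits, with no limit on computation. The bound is given by a scalar delay equation. A stochastic gradient scheme that stores $O(p\log^2p)$ bits attains it without knowing the link function. In Logit, Probit and linear models, one pass needs at least $p\{\log(1/m)-1+m\}$ more observations than offline estimation to reach error $m$. As $R$ grows, the bound converges to the fixed point of approximate message passing. In these models, the optimality of that method therefore extends from first-order methods to all algorithms with subquadratic storage and a bounded number of passes.

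## 1. Introduction

Online methods make semiparametric inference feasible on very large data sets. They read the observations in order, update a short summary and discard the records. Chen, Tamer and Yao (2026) develop such a method for the monotone index model. For a fixed number of covariates, they show that it matches the full-sample estimator to first order. Their motivation, however, is a setting with many covariates and restricted storage. This raises a question that fixed-dimension theory cannot answer: how much precision must be lost because the data are not kept?

Classical efficiency bounds do not help, since they allow unlimited access to the sample. The analysis of a particular algorithm does not help either, since a better summary might exist. One needs a bound that covers every algorithm with the given storage and is sharp in its constant. This paper provides one.

We study the single index model, in which the law of $Y$ given $X\in\mathbb R^p$ depends only on $X^\top\theta$, in the regime $n/p\to\alpha$. Let $j(\gamma)$ be the Fisher information that one observation carries about a forecast of its index, when that forecast has signal-to-noise ratio $\gamma$. Define

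$$
\gamma(t)=\int_{(t-\alpha)_+}^{t}j(\gamma(s))\,ds,\qquad m_R=\frac1{1+\gamma(R\alpha)}. \tag{1.1}
$$

We prove that $m_R$ is the smallest error attainable with $R$ passes and $o(p^2)$ bits. The equation says that precision is a sum over observations, and that each observation contributes according to what was known the last time it was read.

**Contributions.** The first is the lower bound (Theorem 4.1). The algorithm may encode the past in any way and compute without limit. No complexity assumption is used. The storage range is nearly the largest possible, since $O(p^2\log p)$ bits hold the whole sample to high accuracy. The bound also limits the length of confidence intervals.

The second is attainability (Theorem 4.2). Nearly linear storage suffices, and the link need not be known. Thus all storage budgets between $p\log^2p$ and $o(p^2)$ have the same value, and the semiparametric and parametric bounds coincide.

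The third is an explicit price for using a single pass (Corollary 4.3). It is negligible relative to $n$ when $n/p$ is very large, in agreement with fixed-dimension theory. It can be most of the sample when $n/p$ is moderate and the noise is small.

**Related Literature.** The efficiency of averaged stochastic approximation in fixed dimension goes back to Polyak and Juditsky (1992). Lee et al. (2022) and Chen, Tamer and Yao (2026) build online inference on it.

For $R=1$, equation (1.1) is the learning curve that Kinouchi and Caticha (1992) and Opper (1996) found by optimizing within a family of update rules. Manoel et al. (2017) study a mini-batch version. Our attaining algorithm is a sequential form of approximate message passing, or AMP (Bayati and Montanari 2011; Rangan 2011), and we claim no novelty for its mechanism.

The closest lower bounds are of two kinds. Celentano, Montanari and Wu (2020) and Montanari and Wu (2024) prove that AMP is exactly optimal among first-order methods, which alternate matrix-vector products with Lipschitz maps. They allow general product priors, which we do not. Bounds for arbitrary algorithms with limited storage appear in Steinhardt and Duchi (2015), Raz (2019), Sharan, Sidford and Valiant (2019) and Dudeja and Hsu (2024). These concern orders of magnitude. For example, Sharan, Sidford and Valiant show that nearly noiseless regression with subquadratic storage needs order $p\log\log(1/m)$ observations to reach a sufficiently small error $m$. To our knowledge, no earlier result gives the exact error for arbitrary algorithms with subquadratic storage, even for one pass in linear regression.

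Our proof borrows several tools:

- the product structure of communication protocols (Barak et al. 2013);
- additivity of Fisher information along a protocol (Barnes, Han and Özgür 2020), with the van Trees inequality (Gill and Levit 1995);
- weak side information to remove posterior correlations (Montanari 2008; El Alaoui and Montanari 2022);
- many nearly orthogonal replicas (Subag 2024).

The main new step is Proposition B.1. It uses rotational symmetry to replace an arbitrary low-storage algorithm by a finite list of posterior means.

**Organization.** Section 2 gives the model and Section 3 the algorithms. Section 4 states the results and Section 5 concludes. Proofs are in the Appendix.

**Notation.** $\|\cdot\|$ is the Euclidean or operator norm and $\|\cdot\|_F$ the Frobenius norm. $H$, $I$ and $\mathrm{KL}$ denote entropy, mutual information and relative entropy, in nats. $\mathcal W_2$ is the quadratic Wasserstein distance and $\Phi$ the standard normal distribution function. Limits are taken as $p\to\infty$ unless stated otherwise.

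## 2. Model and Offline Benchmark

### 2.1 Single Index Models

Given $\theta$, the observations $(X_i,Y_i)$, $i\le n$, are i.i.d. with $X_i\sim N(0,I_p)$. The response takes values in a closed subset of a Euclidean space and has conditional density $f(y\mid X_i^\top\theta)$ with respect to a $\sigma$-finite measure. Write $\ell(y,z)=\log f(y\mid z)$, with primes for derivatives in $z$.

**Condition 1.** $f$ is positive, $\ell$ is twice continuously differentiable in $z$, $\ell'$ is jointly continuous, and $|\ell''|\le\Lambda<\infty$.

**Condition 2.** $n/p\to\alpha\in(0,\infty)$ and $\theta\sim N(0,I_p/p)$.

Under Condition 2, $\|\theta\|\to1$ and the direction of $\theta$ is uniform. A lower bound under this prior is also a worst-case bound. We measure error by the squared sine of the angle,

$$
\mathcal L(\hat\theta,\theta)=1-\frac{\langle\hat\theta,\theta\rangle^2}{\|\hat\theta\|^2\|\theta\|^2},
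$$

with $\mathcal L=1$ if $\hat\theta=0$. Since $\|\hat\theta-\theta\|^2\ge\|\theta\|^2\mathcal L$, lower bounds carry over to squared error.

**Example 1 (Binary choice).** Let $\Pr(y=1\mid x_0,X)=F(x_0+X^\top\theta)$, with $x_0$ independent of $X$, and take $Y=(y,x_0)$. Condition 1 holds if $\log F$ and $\log(1-F)$ have bounded continuous second derivatives. This covers the Logit, Probit and Cauchy links. One may take $x_0=0$.

**Example 2 (Linear regression).** Let $Y=X^\top\theta+\sigma\varepsilon$, with $\varepsilon\sim N(0,1)$ and $\sigma>0$.

### 2.2 The Information Function

For $\gamma\ge0$ put $m=1/(1+\gamma)$ and consider the scalar experiment

$$
\Omega\sim N(0,1-m),\qquad Z\mid\Omega\sim N(\Omega,m),\qquad Y\mid Z,\Omega\sim f(\cdot\mid Z). \tag{2.1}
$$

Here $Z\sim N(0,1)$ is the index and $\Omega$ is a forecast of it. Define

$$
g^*_\gamma(Y,\Omega)=\mathbb E[\ell'(Y,Z)\mid Y,\Omega],\qquad j(\gamma)=\mathbb E\,g^*_\gamma(Y,\Omega)^2 .
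$$

In Example 2, $j(\gamma)=1/(m+\sigma^2)$. In Example 1, $j(\gamma)$ is the mean of $F_m'^{\,2}/\{F_m(1-F_m)\}$ at $x_0+\Omega$, where $F_m$ is $F$ convolved with $N(0,m)$.

The offline benchmark is the equation

$$
\gamma=\alpha j(\gamma). \tag{2.2}
$$

Let $\gamma_\infty$ be its smallest nonnegative solution and put $m_\infty=1/(1+\gamma_\infty)$. This is the limiting error of AMP. Under their regularity conditions, Barbier et al. (2019) show that the offline Bayes error also corresponds to a solution of (2.2), possibly a larger one. Our proofs do not use that fact.

## 3. The Online Algorithms

### 3.1 Algorithms with Limited Storage

An *$R$-pass, $M$-bit algorithm* reads the sample $R$ times in the same order and holds a state in $\{0,1\}^M$. At each step, the new state is a measurable function of the old state and the current observation. The output $\hat\theta\in\mathbb R^p$ is a function of the final state. These functions are otherwise arbitrary. They may depend on $f$, $n$, $p$, the step number and an independent random seed, none of which counts toward storage.

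The class contains stochastic gradient descent with averaging, momentum or diagonal scaling. It contains first-order methods with a bounded number of iterations, and methods that retain $o(p/\log p)$ observations or sketches. It excludes methods that store a full $p\times p$ preconditioner.

### 3.2 The Attaining Recursion

Split the sample into $K$ consecutive blocks of equal size and put $\delta=\alpha/K$. Turn $t=1,\dots,RK$ reads block $b(t)\equiv t\pmod K$. Given constants $c_t,d_t$ and functions $g_t$, compute

$$
\theta^t=c_t\sum_{s=t-K}^{t-1}\beta^s,\qquad
h_i^t=g_t\big(Y_i,\;X_i^\top\theta^t-c_th_i^{t-K}\big),\qquad
\beta^t=\frac1p\sum_{i\in b(t)}X_ih_i^t-d_t\theta^t. \tag{3.1}
$$

Terms with time index at most zero vanish. The output is $\theta^{RK+1}$. The ideal choices are

$$
\gamma_t=\delta\!\!\sum_{s=\max(1,t-K)}^{t-1}\!\! j(\gamma_s),\qquad c_t=\frac1{1+\gamma_t},\qquad g_t=g^*_{\gamma_t},\qquad d_t=\delta\,\mathbb E\,\partial_\omega g_t(Y,\Omega). \tag{3.2}
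$$

We use smooth approximations of these. The first pass is mini-batch stochastic gradient ascent with shrinkage. On later passes, a block's new contribution replaces its old one. The recursion stores $O(Kp+n)$ numbers.

When $f$ is unknown, we run a slowly growing list of such recursions in parallel and select one on the last $\lfloor\sqrt n\rfloor$ observations. Appendix D gives the rule.

## 4. Statistical Properties

### 4.1 The Efficiency Bound

Lemma A.1 shows that (1.1) has a unique solution and that $m_R\downarrow m_\infty$ as $R\to\infty$.

**Theorem 4.1.** *Let Conditions 1 and 2 hold and fix $R\ge1$. Let $\hat\theta$ be the output of any sequence of $R$-pass, $M$-bit algorithms with $M=o(p^2)$. Then:*

1. *For every $\eta>0$, $\Pr\{\mathcal L(\hat\theta,\theta)\le m_R-\eta\}\to0$.*
2. *For every $w>0$,*

$$
\limsup_{p\to\infty}\frac1p\sum_{k=1}^p\Pr\{|\hat\theta_k-\theta_k|\le w/\sqrt p\}\le2\Phi(w/\sqrt{m_R})-1 .
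$$

By part 2, intervals of a common length with 95% average coverage need half-width at least $1.96\sqrt{m_R/p}$, asymptotically.

Since $m_R\ge m_\infty$, no fixed number of passes with subquadratic storage beats the AMP fixed point. This holds even when (2.2) has a better solution. If $\mathbb E[Z\mid Y]=0$, as for an even link, then $j(0)=0$ and $m_R=1$ for all $R$ and $\alpha$.

The proof has two parts. Appendix B introduces an oracle that announces one posterior mean after each block, and shows that the algorithm knows essentially nothing about $\theta$ beyond these announcements. Appendix C shows that the oracle's precision is a sum of block contributions, each at most about $\delta j$.

### 4.2 Attainability

**Theorem 4.2.** *Let Conditions 1 and 2 hold and fix $R\ge1$. There are $R$-pass algorithms with $O(p\log^2p)$ bits of storage and the following properties.*

1. *If $f$ is known, a version of (3.1) has $\mathcal L(\hat\theta,\theta)\to m_R$ and $\|\hat\theta-\theta\|^2\to m_R$ in probability. Its average coverage converges to the bound in Theorem 4.1(2).*
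2. *A single sequence of algorithms, not depending on $f$, has $\mathcal L(\hat\theta,\theta)\to m_R$ in probability for every $f$ satisfying Condition 1.*

### 4.3 The Price of a Single Pass

Let $\alpha_R(m)$ be the smallest $\alpha$ with $m_R\le m$, for $R=1$ and $R=\infty$.

**Corollary 4.3.** *Let Condition 1 hold with $j(0)>0$. For $m\in(0,1)$ and $\gamma=1/m-1$,*

$$
\alpha_1(m)=\int_0^\gamma\frac{du}{j(u)} .
$$

*If $f(y\mid z)$ is also log-concave in $z$, then $\alpha_\infty(m)=\gamma/j(\gamma)$ and*

$$
\alpha_1(m)-\alpha_\infty(m)\ge\log(1/m)-1+m .
$$

*Equality holds in linear regression. Moreover, $\alpha_1(m)/\alpha_\infty(m)\to1$ as $m\to0$.*

Logit and Probit likelihoods are log-concave. In linear regression the formulas are

$$
\alpha_1(m)=\log(1/m)+\sigma^2(1/m-1),\qquad \alpha_\infty(m)=1-m+\sigma^2(1/m-1).
$$

Take $m=0.01$. With $\sigma^2=1$, one pass needs $103.6p$ observations against $100.0p$ offline. With $\sigma^2=0.01$, it needs $5.60p$ against $1.98p$. No encoding of the past into $o(p^2)$ bits reduces these figures.

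## 5. Conclusion and Extension

With many covariates, limited storage has an exact statistical cost, and a simple recursion pays no more than that cost. Ignorance of the link adds nothing to it. The cost can be reduced only by further passes or by storage of order $p^2$.

The analysis has limits. It uses isotropic Gaussian covariates and a rotation-invariant prior. Condition 1 excludes noiseless responses. The number of passes is fixed, and their order is the same. The link-free algorithm establishes what is possible and is not tuned for practice. Sparse coefficients, reshuffled passes and storage equal to a fixed multiple of $p^2$ remain open.

# Appendix

## A. Preliminaries and Proof of Corollary 4.3

Condition 1 gives $\ell(y,z+h)\ge\ell(y,z)+h\ell'(y,z)-\Lambda h^2/2$. Exponentiating and integrating over $y$ yields $\mathbb E[e^{h\ell'}\mid z]\le e^{\Lambda h^2/2}$. Given $z$, the score therefore has mean zero, variance at most $\Lambda$ and a bounded fourth moment. The same expansion gives

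$$
\mathrm{KL}\{f(\cdot\mid z)\,\|\,f(\cdot\mid z+h)\}\le\Lambda h^2/2. \tag{A.1}
$$

We use two standard formulas. Let $\vartheta$ and $U$ be random vectors with finite fourth moments and let $\mathcal F$ be side information. Put $B_s=\sqrt s\,\vartheta+\xi$, where $\xi$ is standard normal and independent of everything else. In integrated form,

$$
\frac d{ds}I(\vartheta;B_s\mid\mathcal F)=\frac12\,\mathbb E\operatorname{tr}\operatorname{Cov}(\vartheta\mid\mathcal F,B_s), \tag{A.2}
$$

$$
\frac d{ds}\mathbb E\big\|\mathbb E[U\mid\mathcal F,B_s]\big\|^2=\mathbb E\big\|\operatorname{Cov}(U,\vartheta\mid\mathcal F,B_s)\big\|_F^2. \tag{A.3}
$$

The first is due to Guo, Shamai and Verdú (2005). The second is the Itô isometry for the filtering equation (Liptser and Shiryaev 2001, Chapter 8).

**Lemma A.1.** *With $m=1/(1+\gamma)$, we have $0\le j\le\Lambda$ and $(mj)^2\le j'\le4$. If $f$ is log-concave in $z$, then $j'\le mj$. Equation (1.1) has a unique continuous solution, which increases to $\gamma_\infty$.*

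*Proof.* Jensen's inequality gives $j\le\Lambda$. In (2.1), the density of $Z$ given $(Y,\Omega)$ has logarithmic derivative $\ell'(Y,z)-(z-\Omega)/m$. Let $V=\operatorname{Var}(Z\mid Y,\Omega)/m$. Integration by parts against $1$ and $z$ gives

$$
g^*_\gamma=\mathbb E[Z-\Omega\mid Y,\Omega]/m,\qquad \operatorname{Cov}(\ell',Z\mid Y,\Omega)=V-1. \tag{A.4}
$$

The first identity implies $\mathbb E(1-V)=mj$. Observing $\Omega$ is equivalent to observing $\sqrt\gamma Z+\xi$, so (A.3) gives $j'=\mathbb E(1-V)^2$. Hence $j'\ge(mj)^2$, and $j'\le1+\mathbb E(Z-\Omega)^4/m^2=4$. Under log-concavity the covariance in (A.4) is nonpositive. Then $0\le1-V\le1$ and $j'\le mj$.

Since $j$ is Lipschitz, Picard iteration from zero converges to the unique solution of (1.1). Since $j$ is nondecreasing, every iterate is nondecreasing and at most $\gamma_\infty$. The limit of $\gamma(t)$ solves (2.2), so it equals $\gamma_\infty$. ∎

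*Proof of Corollary 4.3.* For $t\le\alpha$, (1.1) reads $\gamma'=j(\gamma)$, which gives the formula for $\alpha_1$. Under log-concavity, $uj'(u)<j(u)$. Thus $u/j(u)$ is strictly increasing, which gives the formula for $\alpha_\infty$.

Lemma A.1 also gives $(1/j)'(u)\le-(1+u)^{-2}$. Therefore

$$
\frac1{j(u)}\ge\frac1{j(\gamma)}+\frac1{1+u}-\frac1{1+\gamma},\qquad 0\le u\le\gamma .
$$

Integrating over $u$ proves the inequality. In linear regression $1/j(u)=\sigma^2+1/(1+u)$, so equality holds. The last claim follows because $j$ has a finite positive limit. ∎

## B. Reduction to an Oracle

### B.1 Blocks and the Oracle

We may assume the algorithm is deterministic, by fixing for each $p$ a nearly most favorable seed. Fix $K\ge\alpha$ and put $\delta=\alpha/K$. Split the sample into blocks $D_1,\dots,D_K$ of size $N=n/K$, after appending fewer than $K$ ignored observations if necessary. Turns and $b(t)$ are as in Section 3.2.

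Let $S_t$ be the algorithm's state after turn $t$. It is a function of $S_{t-1}$ and $D_{b(t)}$. Put $T_t=(S_1,\dots,S_t)$, so that $H(T_t)\le tM$.

The oracle ignores the algorithm's states. Let $\xi_t$ be independent $N(0,I_p)$ vectors, and let $\tau_t\ge0$ be constants chosen below. Starting from an empty $\mathcal G_0$, define

$$
W_t=\sqrt{\tau_tp}\,\theta+\xi_t,\qquad v_t=\mathbb E[\theta\mid\mathcal G_{t-1},W_t,D_{b(t)}],\qquad \mathcal G_t=(\mathcal G_{t-1},W_t,v_t).
$$

Let $\mathcal V_t$ be the span of the $2t$ vectors in $\mathcal G_t$, and $P_t$ the projection onto it. Put $\Delta_t=\theta-v_t$ and $m_t=(1-\|v_t\|^2)_+$. In Appendices B and C the bound in (1.1) is written $m^*$, and $m_t$ always denotes this random variable.

Two properties are used repeatedly.

**(P1) Product structure.** For all $t$ and $s$, the blocks are independent given $(\theta,\mathcal G_t,T_s)$. Indeed, they are independent given $\theta$ and the $W$'s. Each $v_t$ or $S_s$ is a function of one block and of earlier such variables. Conditioning on it preserves independence and leaves the laws of the other blocks unchanged.

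**(P2) Symmetry.** The law of $(\theta,D_1,\dots,D_K,\mathcal G_t)$ is invariant when one orthogonal matrix is applied to $\theta$, every $X_i$ and every vector in $\mathcal G_t$. This follows by induction, since posterior laws in an invariant model are equivariant. Consequently, conditional laws given $\mathcal G_t$ are invariant under the group $\mathbb O_t$ of orthogonal maps that fix $\mathcal V_t$ pointwise.

For $\epsilon>0$, a subscript $\epsilon$ means that independent $N(0,\epsilon^2/p)$ noise is added to every entry.

### B.2 Main Result

**Proposition B.1.** *If $M=o(p^2)$, one can choose $\tau_1,\dots,\tau_{RK}\to0$ so that, for every $t\le RK$:*

- *(a) $I(\theta;T_t\mid\mathcal G_t)=o(p)$.*
- *(b) $\|\Delta_t\|^2=m_t+o_p(1)$. Also $\langle\Delta_t,e\rangle=o_p(1)$ for every unit vector $e$ determined by $(\mathcal G_t,T_t)$. In particular, $\|P_t\Delta_t\|=o_p(1)$.*
- *(c) For each fixed $\epsilon>0$,*

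$$
\mathbb E\,\mathrm{KL}\big\{\operatorname{law}(\theta_\epsilon\mid\mathcal G_t,T_t)\,\big\|\,N(v_t,(m_t+\epsilon^2)I_p/p)\big\}=o(p).
$$

*Summary: We draw $q$ samples from the posterior, with $M/p\ll q\ll p$. Symmetry makes them nearly independent. An $M$-bit state can then carry only about $M/q=o(p)$ nats about each.*

*Proof.* We use induction on $t$. Statement (a) is trivial at $t=0$. Assume it at $t-1$, and write $b=b(t)$.

**Step 1: Revealing a block does not increase the algorithm's advantage.** Put $\iota=I(\theta;T_t\mid\mathcal G_{t-1},D_b)$ and expand it over $S_1,\dots,S_t$ by the chain rule. A state produced while reading block $b$ contributes zero. This includes $S_t$. Any other state $S_s$ is independent of $D_b$ given $(\theta,\mathcal G_{t-1},T_{s-1})$, by (P1). Its contribution is therefore

$$
H(S_s\mid\mathcal G_{t-1},T_{s-1},D_b)-H(S_s\mid\mathcal G_{t-1},T_{s-1},\theta)\le I(\theta;S_s\mid\mathcal G_{t-1},T_{s-1}).
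$$

Summing gives $\iota\le I(\theta;T_{t-1}\mid\mathcal G_{t-1})=o(p)$.

The pair $(\mathcal G_t,D_b)$ carries the same information as $(\mathcal G_{t-1},W_t,D_b)$, and $\xi_t$ is independent noise. Hence, for any $\tau_t$,

$$
I(\theta;T_t\mid\mathcal G_t,D_b)\le\iota. \tag{B.1}
$$

**Step 2: Choice of $\tau_t$.** Choose $\bar\tau\to0$ and integers $q\ge1$ such that

$$
\iota+q=o(p\bar\tau),\qquad M=o(pq).
$$

This is possible because $\iota=o(p)$ and $M=o(p^2)$.

Let $\bar\theta$ and $C$ be the mean and covariance of $\theta$ given $(\mathcal G_t,D_b,T_t)$, viewed as functions of $\tau_t$. Apply (A.2) with and without $T_t$ in the conditioning, and subtract. The difference of the two informations is $I(W_t;T_t\mid\mathcal G_{t-1},D_b)\le\iota$. Also apply (A.3) with $U=\theta$. These give

$$
\int_0^{\bar\tau}\mathbb E\|\bar\theta-v_t\|^2\,d\tau_t\le\frac{2\iota}p,\qquad
\int_0^{\bar\tau}\mathbb E\|C\|_F^2\,d\tau_t\le\frac1p .
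$$

We can therefore fix $\tau_t\le\bar\tau$ with

$$
\mathbb E\|\bar\theta-v_t\|^2+q\,\mathbb E\|C\|_F^2\to0. \tag{B.2}
$$

Now

$$
\|\theta-\bar\theta\|^2=\|\theta\|^2-\|\bar\theta\|^2-2\langle\theta-\bar\theta,\bar\theta\rangle .
$$

The last inner product has mean absolute value at most $\mathbb E[\|C\|^{1/2}\|\bar\theta\|]\to0$, and $\|\theta\|^2\to1$ in $L^1$. Thus

$$
\mathbb E\big|\|\theta-\bar\theta\|^2-m_t\big|\to0. \tag{B.3}
$$

Since $\mathbb E\langle\theta-\bar\theta,e\rangle^2\le\mathbb E\|C\|\to0$ for $e$ as in (b), statement (b) follows.

**Step 3: Replicas.** Let $\Theta$ be a $p\times q$ matrix whose columns are drawn independently from $\operatorname{law}(\theta\mid\mathcal G_t,D_b,T_t)$. Conditionally on $\mathcal G_t$, consider four laws on $p\times q$ matrices:

- $\mathsf P$, the law of $\Theta$;
- $\bar{\mathsf P}$, the average of $\mathsf P$ over Haar measure on $\mathbb O_t$;
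- $\mathsf P^0$, the law obtained if the columns are instead drawn from $\operatorname{law}(\theta\mid\mathcal G_t,D_b)$;
- $\mathsf Q=N(v_t,m_tI_p/p)^{\otimes q}$.

The last three are $\mathbb O_t$-invariant; for $\mathsf P^0$ this is (P2). Joint convexity of relative entropy and (B.1) give

$$
\mathbb E\,\mathrm{KL}(\mathsf P\,\|\,\mathsf P^0)\le q\iota=o(pq). \tag{B.4}
$$

We claim that

$$
\mathbb E\,\mathcal W_2^2(\bar{\mathsf P},\mathsf Q)=o(q), \tag{B.5}
$$

where distances are in Frobenius norm.

Let $\mathcal S$ be the set of $p\times q$ matrices whose columns are orthogonal, lie in $\mathcal V_t^\perp$ and have length $\sqrt{m_t}$. The group $\mathbb O_t$ acts transitively on $\mathcal S$. Let $\varrho(A)$ be the distance from $A$ to $\mathcal S$. Applying one Haar rotation to a random $A$ and to its nearest point in $\mathcal S$ couples the averaged law of $A$ with the uniform law on $\mathcal S$, at cost $\mathbb E\varrho(A)^2$. So it suffices to show that $\mathbb E\varrho^2=o(q)$ under both $\mathsf P$ and $\mathsf Q$, after subtracting $v_t$ from each column.

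The quantity $\|(A^\top A)^{1/2}-\sqrt{m_t}I_q\|_F$ is the distance from $A$ to the matrices with orthogonal columns of length $\sqrt{m_t}$. It is therefore 1-Lipschitz in $A$. Also $(\sqrt x-\sqrt{m_t})^2\le|x-m_t|$. Hence, with $\|\cdot\|_*$ the nuclear norm,

$$
\varrho(A)\le2\|P_tA\|_F+\|A^\top A-m_tI_q\|_*^{1/2}.
$$

Take $A=\Theta-\bar\theta\mathbf 1^\top$. Its columns are conditionally i.i.d. with mean zero and covariance $C$. Then $\mathbb E\|P_tA\|_F^2\le2tq\,\mathbb E\|C\|=o(q)$. Separating the diagonal and off-diagonal parts of $A^\top A$, and using (B.2) and (B.3),

$$
\mathbb E\|A^\top A-m_tI_q\|_*\le q\,\mathbb E\big|\|\theta-\bar\theta\|^2-m_t\big|+\sqrt q\,\big(q^2\mathbb E\|C\|_F^2\big)^{1/2}=o(q).
$$

Replacing $\bar\theta$ by $v_t$ changes $\varrho$ by at most $\sqrt q\,\|\bar\theta-v_t\|$. The same calculation applies to $\mathsf Q$, with $C=m_tI_p/p$ and $q=o(p)$. This proves (B.5).

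**Step 4: Each replica is nearly Gaussian given the state.** For any invariant law $\mathsf L$, the density of $\bar{\mathsf P}_\epsilon$ with respect to $\mathsf L_\epsilon$ is invariant. Therefore

$$
\mathrm{KL}(\mathsf P_\epsilon\|\mathsf L_\epsilon)=\mathrm{KL}(\mathsf P_\epsilon\|\bar{\mathsf P}_\epsilon)+\mathrm{KL}(\bar{\mathsf P}_\epsilon\|\mathsf L_\epsilon).
$$

Taking $\mathsf L=\mathsf P^0$ shows that $\mathrm{KL}(\mathsf P_\epsilon\|\bar{\mathsf P}_\epsilon)\le\mathrm{KL}(\mathsf P\|\mathsf P^0)$. Now take $\mathsf L=\mathsf Q$. By convexity and the formula for the divergence between Gaussian translates,

$$
\mathrm{KL}(\bar{\mathsf P}_\epsilon\|\mathsf Q_\epsilon)\le\frac p{2\epsilon^2}\mathcal W_2^2(\bar{\mathsf P},\mathsf Q).
$$

So (B.4) and (B.5) give $\mathbb E\,\mathrm{KL}(\mathsf P_\epsilon\|\mathsf Q_\epsilon)=o(pq)$. Adding $T_t$ to the conditioning,

$$
\mathbb E\,\mathrm{KL}\{\operatorname{law}(\Theta_\epsilon\mid\mathcal G_t,T_t)\,\|\,\mathsf Q_\epsilon\}
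=I(\Theta_\epsilon;T_t\mid\mathcal G_t)+\mathbb E\,\mathrm{KL}(\mathsf P_\epsilon\|\mathsf Q_\epsilon)\le tM+o(pq)=o(pq).
$$

Relative entropy with respect to a product measure is at least the sum of the marginal relative entropies. Given $(\mathcal G_t,T_t)$, each column of $\Theta$ has the law of $\theta$. Dividing by $q$ proves (c).

**Step 5: Removing the smoothing.** Statement (c) implies $I(\theta_\epsilon;T_t\mid\mathcal G_t)=o(p)$. Moreover,

$$
I(\theta;T_t\mid\mathcal G_t)\le I(\theta_\epsilon;T_t\mid\mathcal G_t)+I(\theta;T_t,\mathcal G_t\mid\theta_\epsilon).
$$

The pair $(T_t,\mathcal G_t)$ is a function of the sample and $W_1,\dots,W_t$. The last term is thus at most the expected divergence between their laws under the parameters $\theta$ and $\theta_\epsilon$. By (A.1), this is at most

$$
\frac{\epsilon^2}2\Big(n\Lambda+p\sum_{s\le t}\tau_s\Big).
$$

Divide by $p$, let $p\to\infty$, and then let $\epsilon\to0$. This proves (a). ∎

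## C. The Oracle's Precision and Proof of Theorem 4.1

*Summary: We show that $1/m_t-1$ is at most a sum of $K$ block contributions, and that each is at most about $\delta j$. Gronwall's inequality then gives (1.1).*

### C.1 Scores

Let $\mathbf X_b$ be the $N\times p$ covariate matrix of block $b$, and let $\ell_b'$ collect its scores $\ell'(Y_i,X_i^\top\theta)$. We use the standard Gaussian matrix bounds

$$
\|\mathbf X_b\|\le\sqrt p\,(1+\sqrt\delta+o_p(1)),\qquad
\|\mathbf X_b\mathbf X_b^\top/p-I_N\|\le3\sqrt\delta+o_p(1),
$$

and $\max_i|\|X_i\|^2/p-1|=o_p(1)$.

Let $\nu$ be the posterior density given the whole sample and all the $W_t$. Its normalized score at $\theta$ is

$$
\psi=\frac1p\nabla\log\nu(\theta)=-\theta+\sum_{b=1}^K\zeta_b+\sum_{t=1}^{RK}\sqrt{\tau_t/p}\,\xi_t,\qquad \zeta_b=\frac1p\mathbf X_b^\top\ell_b'.
$$

The last sum tends to zero in $L^2$.

**Lemma C.1.** *Let $\mathcal F$ be determined by the sample and the $W_t$. Let $\phi:\mathbb R^p\to\mathbb R^p$ be an $\mathcal F$-measurable smooth map with bounded derivatives, such that $\|\phi(0)\|+\sup\|\nabla\phi\|=O_p(1)$. Then*

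$$
\big\langle\mathbb E[\psi\mid\mathcal F,\theta],\phi(\theta)\big\rangle+p^{-1}\operatorname{div}\phi(\theta)=o_p(1).
$$

*Proof.* Multiplying $\phi$ by an $\mathcal F$-measurable indicator, we may assume the $O_p(1)$ bound is a constant. Two integrations by parts give

$$
\int\big(\operatorname{div}\phi+\langle\nabla\log\nu,\phi\rangle\big)^2d\nu
=\int\big\{\operatorname{tr}[(\nabla\phi)^2]-\phi^\top(\nabla^2\log\nu)\phi\big\}\,d\nu .
$$

There are no boundary terms, since the integrands grow polynomially and $\nu$ has all moments almost surely. With $\mathbf X$ the full covariate matrix,

$$
\|\nabla^2\log\nu\|\le p\Big(1+\sum_t\tau_t\Big)+\Lambda\|\mathbf X\|^2 .
$$

The right side of the identity therefore has expectation $O(p)$. Divide by $p^2$ and take the conditional expectation given $(\mathcal F,\theta)$. ∎

### C.2 Precision Is a Sum of Block Contributions

Define

$$
u_t=\mathbb E[\zeta_{b(t)}\mid\mathcal G_t,\theta],\qquad \chi_t=-\theta+\sum_{s=t-K+1}^tu_s,
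$$

with $u_s=0$ for $s\le0$. By (P1), the conditional mean of $\zeta_b$ changes only when block $b$ is read. Hence, for $b=b(t)$,

$$
\mathbb E[\psi\mid\mathcal G_t,\theta]=\chi_t+o_p(1),\qquad
\mathbb E[\psi\mid\mathcal G_t,D_b,\theta]=\chi_t-u_t+\zeta_b+o_p(1). \tag{C.1}
$$

Given $\theta$, the $\zeta_b$ are independent and centered, with covariance at most $(N\Lambda/p^2)I_p$. Thus $\langle\zeta_b,\theta\rangle$ and $\langle\zeta_b,\zeta_{b'}\rangle$, for $b\ne b'$, tend to zero in $L^2$. For distinct turns $s,s'\ge1$ in $(t-K,t]$, (P1) gives

$$
\langle u_s,u_{s'}\rangle=\mathbb E[\langle\zeta_{b(s)},\zeta_{b(s')}\rangle\mid\mathcal G_t,\theta]=o_p(1).
$$

Likewise $\langle u_s,\theta\rangle=o_p(1)$. Therefore $\|\chi_t\|^2=1+\sum_s\|u_s\|^2+o_p(1)$.

Next, $\|\zeta_b\|^2\le4\Lambda\delta+o_p(1)$ and $\mathbb E\|\zeta_b\|^4=O(1)$. By Jensen's inequality,

$$
\|u_t\|^2\le4\Lambda\delta+o_p(1). \tag{C.2}
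$$

Lemma C.1 with $\phi(\theta)=\theta-v_t$ gives $\langle\chi_t,\Delta_t\rangle=-1+o_p(1)$. Put $\Gamma_t=1/m_t-1$. The Cauchy–Schwarz inequality and Proposition B.1(b) yield

$$
\Gamma_t\le\sum_{s=t-K+1}^t\|u_s\|^2+o_p(1). \tag{C.3}
$$

In particular, $m_t\ge1/(1+4\Lambda\alpha)-o_p(1)$. This lower bound does not depend on $K$. We work on the event, of probability tending to one, where every $m_t$ exceeds half of it.

By (P2), $u_t$ is fixed by every orthogonal map that fixes $\mathcal V_t$ and $\theta$. So $u_t$ and $\chi_t$ lie in $\mathcal V_t+\mathbb R\Delta_t$. Lemma C.1, with $\phi$ constant and equal to each vector of an orthonormal basis of $\mathcal V_t$, gives $\|P_t\chi_t\|=o_p(1)$. Since $\Delta_t$ is asymptotically orthogonal to $\mathcal V_t$,

$$
\chi_t=-\frac{\Delta_t}{m_t}+o_p(1),\qquad u_t=e_t+r_t\Delta_t+o_p(1), \tag{C.4}
$$

where $e_t=P_tu_t$ and $r_t=\langle u_t,\Delta_t\rangle/m_t$.

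### C.3 The Contribution of One Block

Write $o_*(1)$ for a term that tends to zero in probability, uniformly in $t\le RK$, when first $p\to\infty$ and then $K\to\infty$.

**Proposition C.2.** $\big(\|u_t\|^2/\delta-j(\Gamma_t)\big)_+=o_*(1)$.

*Proof.* Fix $t$ and let $b=b(t)$. Define vectors in $\mathbb R^N$ and a scalar by

$$
z=\mathbf X_b\theta,\qquad \bar z=\mathbf X_bv_t,\qquad a=\mathbf X_be_t,\qquad \omega=\bar z-m_ta,\qquad \kappa_t=\|e_t\|^2/\delta .
$$

**Step 1: Only $e_t$ matters.** Since $\bar z=\mathbb E[z\mid\mathcal G_t,D_b]$, both $\mathbb E\|\bar z\|^2$ and $\mathbb E\|z-\bar z\|^2$ are at most $N$. Hence

$$
\mathbb E|\langle u_t,\Delta_t\rangle|\le p^{-1}\mathbb E|\langle\ell_b',z-\bar z\rangle|\le\sqrt\Lambda\,N/p .
$$

So $r_t$ is of order $\delta$ in probability, uniformly in $t$ and $K$. By (C.4), $\|u_t\|^2/\delta=\kappa_t+o_*(1)$. It remains to bound $\kappa_t$.

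**Step 2: Identities for the rows of the block.** By (C.1) and (C.4),

$$
\mathbb E[\psi\mid\mathcal G_t,D_b,\theta]=\zeta_b-(1/m_t+r_t)\Delta_t-e_t+o_p(1). \tag{C.5}
$$

Lemma C.1 with constant $\phi\in\mathcal V_t$ gives $P_t\zeta_b=e_t+o_p(1)$. Taking the inner product with $e_t$, and using the bound on $\|\mathbf X_b\|$, we obtain

$$
\frac1N\sum_ia_i\ell_i'=\kappa_t+o_*(1),\qquad \frac1N\sum_ia_i^2\le\kappa_t+o_*(1). \tag{C.6}
$$

Now let $h$ be smooth with compact support. For a vector $e\in\mathcal V_t$ determined by $\mathcal G_t$, apply Lemma C.1 to

$$
\phi_e(\theta)=\frac1N\sum_{i\in b}X_i\,h(X_i^\top\theta,Y_i,\bar z_i,X_i^\top e).
$$

For fixed $K$, the expression in the lemma is Lipschitz in $e$ with an $O_p(1)$ constant, and $\dim\mathcal V_t\le2RK$. A finite net shows that the conclusion holds uniformly over bounded sets of $e$. We may therefore substitute $e=e_t$.

Write $h_i=h(z_i,Y_i,\bar z_i,a_i)$. The terms of the identity are

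$$
p^{-1}\operatorname{div}\phi=\frac1N\sum_i\partial_zh_i+o_p(1),\qquad
\langle\zeta_b,\phi\rangle=\frac1N\sum_ih_i\ell_i'+o_*(1),
$$

$$
\langle\Delta_t,\phi\rangle=\frac1N\sum_ih_i(z_i-\bar z_i),\qquad
\langle e_t,\phi\rangle=\frac1N\sum_ih_ia_i .
$$

The term containing $r_t$ is $o_*(1)$ by Step 1. Thus (C.5) gives

$$
\frac1N\sum_i\Big\{\partial_zh_i+h_i\Big(\ell_i'-\frac{z_i-\omega_i}{m_t}\Big)\Big\}=o_*(1). \tag{C.7}
$$

**Step 3: The limiting row distribution.** Suppose the proposition fails. Then there are $\eta>0$ and a sequence of triples $(K,t,p)$, with $K\to\infty$, along which

$$
\Pr\{\kappa_t\ge j(\Gamma_t)+\eta\}\ge\eta .
$$

We may take $p$ so large at each stage that $N\to\infty$ and all the error terms above vanish in probability, for a countable $C^1$-dense family of functions $h$.

Consider the empirical distribution of $(z_i,Y_i,\bar z_i,a_i)$ over the block, together with $m_t$, $\kappa_t$ and the empirical means of $a_i^2$ and $\ell_i'^{\,4}$. These are tight, by Step 1, (C.2) and (C.6). Pass to a subsequence and use a Skorokhod representation. Almost every realization of the limit consists of numbers $m\in(0,1]$ and $\kappa\ge0$ and a law for $(Z,Y,\bar Z,A)$. With $\Omega=\bar Z-mA$, this law has three properties:

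1. $Z\sim N(0,1)$ and $Y\mid Z\sim f(\cdot\mid Z)$. This is the law of large numbers.
2. $\mathbb EA^2\le\kappa$ and $\mathbb E[A\,\ell'(Y,Z)]=\kappa$. This is (C.6), since the moment bounds make $a_i\ell_i'$ uniformly integrable.
3. $\mathbb E[\partial_zh+h\{\ell'(Y,Z)-(Z-\Omega)/m\}]=0$ for every smooth compactly supported $h(Z,Y,\bar Z,A)$. This is (C.7).

Let $\varphi_m$ be the $N(0,m)$ density. Property 3 is a first-order differential equation for the conditional law of $Z$ given $(Y,\bar Z,A)$. Its solution is the density

$$
\frac{\varphi_m(z-\Omega)f(Y\mid z)}{\bar f(Y\mid\Omega)},\qquad \bar f(y\mid\omega)=\int\varphi_m(z-\omega)f(y\mid z)\,dz .
$$

In particular, $Z$ is independent of $A$ given $(Y,\Omega)$.

Let $Q_y$ be the law of $\Omega$ given $Y=y$, and let $f_Y$ be the marginal density of $Y$. Compute the density of $Z$ given $Y=y$ from the last display, and again from property 1. Cancelling $f(y\mid z)>0$ gives

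$$
\int\varphi_m(z-\omega)\,\frac{f_Y(y)\,Q_y(d\omega)}{\bar f(y\mid\omega)}=\varphi_1(z).
$$

Integrating over $z$ shows that the mixing measure has mass one. By Fourier transform, it equals $N(0,1-m)$. Hence $(\Omega,Z,Y)$ has exactly the law (2.1), with $\gamma=1/m-1$. Property 2 now gives

$$
\kappa=\mathbb E[A\,g^*_\gamma(Y,\Omega)]\le\sqrt{\kappa\,j(\gamma)} .
$$

So $\kappa\le j(1/m-1)$ almost surely. Since $j$ is continuous, this contradicts the choice of the sequence. ∎

### C.4 Proof of Theorem 4.1

There are $RK$ turns and $RK\delta=R\alpha$. By (C.2) and Proposition C.2,

$$
\sum_{s\le RK}\big(\|u_s\|^2-\delta j(\Gamma_s)\big)_+=o_*(1).
$$

Thus (C.3) gives, simultaneously for all $t$,

$$
\Gamma_t\le\delta\sum_{s=\max(1,t-K+1)}^tj(\Gamma_s)+\mathcal E,
$$

with a single nonnegative error $\mathcal E=o_*(1)$.

The function $j\circ\gamma$ is nondecreasing and bounded by $\Lambda$. So the same sum, with $\gamma(s\delta)$ in place of $\Gamma_s$, is at most $\gamma(t\delta)+\Lambda\delta$. Put $x_t=(\Gamma_t-\gamma(t\delta))_+$. Since $0\le j'\le4$,

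$$
x_t\le4\delta\sum_{s\le t}x_s+\mathcal E+\Lambda\delta .
$$

For $\delta\le1/8$, the discrete Gronwall inequality gives $x_{RK}\le2e^{8R\alpha}(\mathcal E+\Lambda\delta)$. Therefore

$$
m_{RK}\ge m^*-o_*(1). \tag{C.8}
$$

For part 1, apply Proposition B.1(b) to $e=\hat\theta/\|\hat\theta\|$. It gives $|\langle e,\theta\rangle|\le\|v_{RK}\|+o_p(1)$, so $\mathcal L(\hat\theta,\theta)\ge m_{RK}-o_p(1)$. The left side does not depend on $K$, and (C.8) finishes the proof.

For part 2, apply superadditivity over coordinates and Pinsker's inequality to Proposition B.1(c). On average over $k$, the conditional law of $(\theta_\epsilon)_k$ approaches $N((v_{RK})_k,(m_{RK}+\epsilon^2)/p)$ in expected total variation. The added noise exceeds $\sqrt{\epsilon/p}$ in absolute value with probability $2\Phi(-\epsilon^{-1/2})$. The average coverage is thus at most

$$
\mathbb E\Big[2\Phi\Big(\frac{w+\sqrt\epsilon}{\sqrt{m_{RK}+\epsilon^2}}\Big)-1\Big]+2\Phi(-\epsilon^{-1/2})+o(1).
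$$

Let $p\to\infty$, then $K\to\infty$ using (C.8), and finally $\epsilon\to0$. ∎

## D. Proof of Theorem 4.2

### D.1 State Evolution

Fix $K$, constants $c_t$ and smooth compactly supported functions $g_t$. Let $(Z,Y)$ be as in (2.1) and let $G$ be an independent standard normal variable. With sums over $\max(1,t-K)\le s<t$, define recursively

$$
\Omega_t=c_t\Big\{Z\sum\mu_s+G\Big(\sum\rho_s\Big)^{1/2}\Big\},\qquad \rho_t=\delta\,\mathbb E\,g_t(Y,\Omega_t)^2,
$$

$$
\mu_t=\delta\,\frac{\mathbb E[g_t(Y,\Omega_t)(Z-\mathbb E[Z\mid\Omega_t])]}{\operatorname{Var}(Z\mid\Omega_t)},\qquad d_t=\delta\,\mathbb E\,\partial_\omega g_t(Y,\Omega_t).
$$

**Lemma D.1.** *For recursion (3.1) with these $d_t$, the empirical distribution of the coordinates of $\sqrt p\,(\theta,\theta^t)$ converges to the law of $(Z,\Omega_t)$, in $\mathcal W_2$ and in probability.*

*Proof.* Suppose first that $Y$ is a Lipschitz function of the index and an independent uniform variable. The statement is then the AMP state evolution theorem of Bayati and Montanari (2011) and Javanmard and Montanari (2013), in the form with dependence on earlier iterates used by Celentano, Montanari and Wu (2020). We apply it with the block label as row information and $h_i^t=0$ outside block $b(t)$.

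That theorem gives $\beta^s$ the signal $\mu_s\theta$ and Gaussian noise, whose covariance across turns is the limit of $p^{-1}\sum_ih_i^sh_i^{s'}$. This covariance is zero for distinct blocks. Its two correction terms reduce to $c_th_i^{t-K}$ and $d_t\theta^t$.

For general $f$, we use the following stability property. Since $\|\mathbf X\|=O_p(\sqrt p)$ and the $g_t$ are Lipschitz, induction over the finitely many turns shows that $\theta^t$ changes little when the coefficients change little and the evaluations of $g_t$ change little in mean square. Represent $Y$ as a measurable function of the index and a uniform variable, and approximate that function in probability by Lipschitz ones. The iterates and the quantities $\mu_t,\rho_t,d_t$ all converge under this approximation. The lemma follows. ∎

### D.2 Known Link

If $j(0)=0$, then $m_R=1$ and the output zero suffices. Assume $j(0)>0$.

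Take $c_1=0$ and $\gamma_1'=0$. For $t\ge2$ take

$$
c_t=\frac{\sum\mu_s}{(\sum\mu_s)^2+\sum\rho_s},\qquad \gamma_t'=\frac{(\sum\mu_s)^2}{\sum\rho_s}.
$$

Then $(\Omega_t,Z,Y)$ has the law (2.1) with $\gamma=\gamma_t'$. By (A.4), $\mu_t=\delta\,\mathbb E[g_t\,g^*_{\gamma_t'}]$.

Choose $g_t$ within $\eta$ of $g^*_{\gamma_t'}$ in $L^2$. Both $\mu_t$ and $\rho_t$ then equal $\delta j(\gamma_t')+O(\eta)$. As $\eta\to0$, $\gamma_t'$ converges to the $\gamma_t$ of (3.2). That recursion is a Riemann sum scheme for (1.1), so Gronwall's inequality gives $\gamma_{RK+1}\to\gamma(R\alpha)$ as $K\to\infty$.

By Lemma D.1, the loss and the squared error both converge to $m'=1/(1+\gamma'_{RK+1})$. The empirical law of the coordinate errors, scaled by $\sqrt p$, converges to $N(0,m')$. Letting $K\to\infty$ and $\eta\to0$ slowly enough with $p$ proves the limits in part 1.

By the stability property, rounding stored numbers to $O(\log p)$ bits does not affect these limits. Taking $K\le\log p$ gives the storage bound.

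### D.3 Unknown Link

Enumerate all recursions (3.1) with rational $c_t,d_t$ and with $g_t$ in a countable family of smooth compactly supported functions that is dense in the uniform norm. The list does not depend on $f$. By Section D.2 and stability, for every $f$ and $\eta>0$, some fixed member has loss at most $m_R+\eta$ with probability tending to one.

Run an initial segment of the list on the first $n-n_0$ observations, where $n_0=\lfloor\sqrt n\rfloor$. Let the segment grow slowly enough that it has at most $\log p$ members and uses $O(p\log^2p)$ bits.

Let $\varsigma_1,\varsigma_2,\dots$ be uniformly dense among the continuous compactly supported functions of $Y$ that are bounded by one. At the end of the last pass, use the remaining observations to compute, for each candidate's unit direction $e$,

$$
\hat\Xi(e)=\sum_{k\le\log p}2^{-k}\Big|\frac1{n_0}\sum_{i>n-n_0}\varsigma_k(Y_i)X_i^\top e\Big| .
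$$

Output the candidate with the largest value.

Since $X$ is Gaussian,

$$
\mathbb E[\varsigma_k(Y)X^\top e\mid\theta,e]=\frac{\langle e,\theta\rangle}{\|\theta\|^2}\,\mathbb E[\varsigma_k(Y)X^\top\theta\mid\theta].
$$

Each sample mean has conditional variance at most $1/n_0$. Hence, uniformly over the candidates,

$$
\hat\Xi(e)=\Xi_0|\langle e,\theta\rangle|+o_p(1),\qquad \Xi_0=\sum_k2^{-k}\big|\mathbb E[\varsigma_k(Y)Z]\big| .
$$

By (A.4), $j(0)=\mathbb E\{\mathbb E[Z\mid Y]^2\}$. So $\Xi_0>0$ whenever $j(0)>0$, and the selected candidate then has loss at most $m_R+o_p(1)$. If $j(0)=0$, this bound is trivial. Theorem 4.1 supplies the reverse inequality, which proves part 2. ∎
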